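\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fb}{\mathfrak b}

\begin{document}

\title[A Schr\"odinger operator without invariant subspaces]
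{A magnetic Schr\"odinger operator with small absorption
and no invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The invariant subspace problem is shown to have a negative answer for
elliptic differential operators. A semibounded self-adjoint magnetic
Schr\"odinger operator $A_0$ in $\BR^3$ with smooth coefficients and a smooth
real function $W$ with arbitrarily small supremum norm are constructed, such
that the resolvent of $A_0+iW$ has no nontrivial closed invariant subspace.

Every nonzero state is therefore cyclic for the corresponding heat and
Schr\"odinger evolutions. The operator has a Nagy--Foia\c{s} type model in a
parabolic domain, and the characteristic function of this model cannot be
factorized.
\end{abstract}

\maketitle

\section*{INTRODUCTION}

We study the invariant subspaces of operators of the form
\begin{equation}\label{defA}
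A=A_0+iW,\qquad A_0=(-i\nabla-\ba)^2+Q,
\end{equation}
acting on $L^2(\BR^3)$. Here $\ba$, $Q$ and $W$ are real and smooth, $A_0$ is
self-adjoint, $A_0\ge I$, and $W$ is bounded.

Hilbert spaces are complex and subspaces are closed. A subspace is called
\emph{invariant} for $A$ if it is invariant under the bounded operator
$A^{-1}$, and \emph{nontrivial} if it is neither zero nor the whole space.

An operator \eqref{defA} with small $W$ is close to a self-adjoint one in many
respects. Its spectrum lies in a thin half-strip, and $iA$ generates a group.
It also belongs to the class $A_0+i\psi(A_0)F\psi(A_0)$ for which Yakubovich
\cite{Y} constructed a Nagy--Foia\c{s} type model in a parabolic domain. The
model gives an $H^\infty$ calculus and a skew normal dilation, and it
translates the search for invariant subspaces into the factorization of a
characteristic function. Elliptic operators with lower order perturbations are
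the motivating examples of \cite{Y}. The basic question left by this approach
is whether such operators have any spectral decomposition at all.

The known positive answers require some compactness. If $A_0^{-1}$ is in a
Schatten class, the root vectors are complete by Keldysh's theorem \cite{GK}.
A bounded operator has nontrivial invariant subspaces if its imaginary part
lies in the Matsaev ideal \cite{Mats}. On a real Hilbert space, compactness of
the skew-symmetric part suffices, by a theorem of Simoni\v{c} \cite{Sim}; see
also \cite{LS}.

For general bounded operators the answer is now known to be negative. After
the solution of the hyperinvariant subspace problem in \cite{OAI}, a Hilbert
space operator without nontrivial invariant subspaces was constructed in
\cite{Cl}. We refer to \cite{Tao} for an exposition and a survey, and to
\cite{Bad}, \cite{BCNR} for refinements. The operator of \cite{Cl} is a limit
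of amplified nilpotent matrices, and at every step one is free to add any
small matrix perturbation. To our knowledge, no differential operator without
invariant subspaces has been found.

Our main result, Theorem \ref{main}, asserts that \emph{there is an operator
\eqref{defA}, with $\sup|W|$ as small as one wishes, that has no nontrivial
invariant subspace.}

We take from \cite{Cl} the following scheme, in the form given to it in
\cite[Lemma 2.3]{Bad}. At each step the space is doubled, and the old space is
placed diagonally between two copies. Functions of the new operator should act
almost independently on the two copies, and should also lead from the first
copy to the second. Chebyshev's inequality then shows that all nonzero vectors
are cyclic in the limit.

The way these properties are obtained here is different. A differential
operator in a bounded region has infinitely many eigenvalues and is far from
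nilpotent. Moreover, we may change it only near the boundary, since the
coefficients have to converge. Our two copies are the even and the odd
functions with respect to a mirror. A rank one perturbation makes their
spectra disjoint in a large disc, and Mergelyan's theorem gives the
independence. Next, a scalar output of the even system is fed into the odd
system through a long, weakly coupled chain. A single Jordan cell of this
chain detects any prescribed finite set of modes of both systems. Finally, the
chain is realized by a microscopic structure placed at one point of the
mirror.

The ingredients have classical sources. Long Jordan cells are a standard tool
in the approximation theory of operators \cite{Her}. Our input and output are
point interactions \cite{AGHH} with an inner structure in the sense of Pavlov
\cite{Pav}. The approximation of graph Hamiltonians by differential operators
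goes back to Colin de Verdi\`ere \cite{CdV}.

The paper is organized as follows. Section 1 contains the main result and its
consequences. In Section 2 we construct the chain. In Section 3 we state which
finite-dimensional couplings can be realized by Schr\"odinger operators.
Section 4 is devoted to the inductive step. In Section 5 we prove the theorem
and indicate what remains open. The proofs of auxiliary statements are
collected in Section 6.

\section{THE MAIN RESULT AND ITS CONSEQUENCES}

A number $\eps>0$ is fixed throughout. We put
\[
\Pi=\{z:\ \Re z>1,\ |\Im z|<\eps\},\qquad D_r=\{z:\ |z|<r\}.
\]

\begin{theorem}\label{main}
There exist $\ba\in C^\infty(\BR^3,\BR^3)$ and $Q,W\in C^\infty(\BR^3,\BR)$
with the following properties.

{\rm(1)} The operator $(-i\nabla-\ba)^2+Q$ is essentially self-adjoint on
$C_0^\infty(\BR^3)$, and its closure satisfies $A_0\ge I$.

{\rm(2)} $|W|\le\eps$ everywhere.

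{\rm(3)} The operator $A=A_0+iW$ has no nontrivial invariant subspace.
\end{theorem}

The set $\BC\setminus\overline\Pi$ is connected and free of the spectrum of
$A$. Hence all the resolvents $(A-\la I)^{-1}$, $\la\notin\overline\Pi$, have
the same invariant subspaces. In particular, we may replace $W$ by $W+\eps$
and obtain a dissipative example. Since a resolvent is the Laplace transform
of a semigroup, we also get the following.

\begin{corollary}
For every nonzero $x\in L^2(\BR^3)$, each of the orbits
$\{e^{-tA}x\}_{t\ge0}$, $\{e^{itA}x\}_{t\ge0}$, $\{e^{-itA}x\}_{t\ge0}$ has
dense linear span.
\end{corollary}

With $\psi(t)=(1+t)^{1/4}$ we have $W=\psi(A_0)F\psi(A_0)$ for a bounded $F$.
By \cite[\S5]{Y}, $A$ is similar to multiplication by $z$ on
$E^2/\Theta E^2$. Here $E^2$ is a vector-valued Smirnov class in a parabolic
domain. The generalized characteristic function $\Theta$ is two-sided
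admissible, that is, bounded, analytic and boundedly invertible on the
boundary.

\begin{corollary}
If $\Theta=\Theta_1\Theta_2$ with two-sided admissible factors, then one of
the factors is an invertible multiplier of $E^2$.
\end{corollary}

Indeed, $\Theta_1E^2/\Theta E^2$ is an invariant subspace of the model
operator.

\section{COUPLING OF TWO SYSTEMS THROUGH A CHAIN}

All operators in this section have compact resolvents. We write $P_\la(B)$
for the Riesz projection of $B$ at $\la$, and $P^r(B)$ for the sum of these
projections over $\la\in D_r$. Given a vector $c$, we say that $(B,c)$ is
\emph{observable at $\la$} if no nonzero vector in $\ker(B-\la I)$ is
orthogonal to $c$. It is \emph{observable in $D_r$} if this holds for all
$\la\in D_r$.

\begin{lemma}\label{cell}
Let $\mu\notin\sigma(B)$ and $\rho>0$, where $B$ acts on $X$. Define $B_N$ on
$X\oplus\BC^N$ by
\[
B_N(x,k)=\big(Bx,\ (\mu k_j+\rho k_{j-1})_{j=1}^N\big),\qquad
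k_0=\langle x,c\rangle .
\]
Suppose that $|\la-\mu|<\rho$ and that $(B,c)$ is observable at $\la$. Then
for every $\eta>0$ and all sufficiently large $N$ there is a constant $C_N$
such that
\begin{equation}\label{dom}
\|P_\la(B)x\|\le\eta\|u\|+C_N\|P_\mu(B_N)u\|,\qquad u=(x,k).
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta=(z-\mu)/\rho$ and $F_x(\zeta)=\langle(zI-B)^{-1}x,c\rangle$. The
last coordinate of $(zI-B_N)^{-1}u$ equals
\[
\zeta^{-N}\Big(F_x(\zeta)+\rho^{-1}\sum_{j=1}^Nk_j\zeta^{j-1}\Big).
\]
If $P_\mu(B_N)u=0$, this function is regular at $\zeta=0$. In that case the
first $N$ Taylor coefficients of $F_x$ are bounded by $\|u\|/\rho$.

Suppose that for infinitely many $N$ there are unit vectors
$(x_N,k^N)\in\ker P_\mu(B_N)$ with $\|P_\la(B)x_N\|\ge\eta$. Let $x$ be a weak
limit point of $x_N$. Then $P_\la(B)x\ne0$, because $P_\la(B)$ has finite
rank. All Taylor coefficients of $F_x$ are bounded by $1/\rho$, so the
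meromorphic function $F_x$ has no poles in the unit disc. Therefore all the
vectors $(B-\la I)^jP_\la(B)x$, $j\ge0$, are orthogonal to $c$. The last
nonzero one is an eigenvector, which contradicts observability.

Thus for large $N$, \eqref{dom} holds on $\ker P_\mu(B_N)$. For a general $u$,
apply it to $u-P_\mu(B_N)u$.
\end{proof}

\begin{proposition}\label{chain}
Let $B_\pm$ act on $X_\pm$, and let $d_\pm\in X_\pm$ be unit vectors such that
$(B_+,d_+)$ and $(B_-^*,d_-)$ are observable in $D_r$. Let $\gamma\subset D_r$
be a nonconstant path passing through all eigenvalues of $B_+$ and $B_-$ in
$D_r$.

For any $\rho,\eta>0$ there are points $\beta_1,\dots,\beta_\nu$ and $\mu$ on
$\gamma$ such that the operator
\begin{equation}\label{Atilde}
\begin{gathered}
\wt A(u_+,k,u_-)=\big(B_+u_+,\ (\beta_jk_j+\rho k_{j-1})_{j=1}^\nu,\
B_-u_-+\rho k_\nu d_-\big),\\
k_0=\langle u_+,d_+\rangle,
\end{gathered}
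\end{equation}
on $X_+\oplus\BC^\nu\oplus X_-$ has the following property. Whenever
\begin{equation}\label{visible}
\|P^r(B_+)u_+\|>\eta\|u\|,\qquad \|P^r(B_-)^*v_-\|>\eta\|v\|,
\end{equation}
there is a polynomial $g$ with $g(\mu)=0$ and
$\langle g(\wt A)P_\mu(\wt A)u,v\rangle\ne0$.
\end{proposition}

\begin{proof}
Choose distinct points $\mu_1,\dots,\mu_s$ on $\gamma$, outside the spectra of
$B_\pm$, such that $|\mu_{j+1}-\mu_j|<\rho$ and the discs $|z-\mu_j|<\rho$
cover $\gamma$. Put $\mu=\mu_s$.

Starting with $B^{(0)}=B_+$, let $B^{(j)}$ be obtained by attaching to
$B^{(j-1)}$ a cell with eigenvalue $\mu_j$, as in Lemma \ref{cell}. We use
$c=d_+$ for $j=1$, and the last basis vector of the preceding cell for $j>1$.
Every $B^{(j)}$, together with its last basis vector, is observable in $D_r$.
Indeed, if the last coordinate of an eigenvector vanishes, then the eigenvalue
equations, read backwards, give $k=0$ and $\langle u_+,d_+\rangle=0$.

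Let $\Lambda_j$ be the set of eigenvalues of $B_+$ in $D_r$ that lie in the
first $j$ discs. We claim that the lengths of the cells can be chosen
successively so that, for all $u$ in the space of $B^{(j)}$,
\[
\sum_{\la\in\Lambda_j}\|P_\la(B_+)u_+\|\le\frac{j\eta}{s}\,\|u\|
+C_j\|P_{\mu_j}(B^{(j)})u\| .
\]
For $j=1$ this follows from Lemma \ref{cell}. To pass from $j$ to $j+1$, apply
that lemma to $B^{(j)}$, with a sufficiently small number in place of $\eta$,
at the point $\mu_j$ and at the points of $\Lambda_{j+1}\setminus\Lambda_j$.
We use here that, by triangularity, the $X_+$ component of $P_\la(B^{(j)})u$
is $P_\la(B_+)u_+$. Put $\wh B_+=B^{(s)}$.

Do the same with $(B_-^*,d_-)$ and the points $\bar\mu_j$, and let $\wh B_-$
be the adjoint of the resulting operator. Its chain starts with a cell at
$\mu$ and ends at $d_-$. Join the end of the chain of $\wh B_+$ to the
beginning of the chain of $\wh B_-$ by one more matrix entry $\rho$. We obtain
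an operator
\[
\wt A=\begin{pmatrix}\wh B_+&0\\ *&\wh B_-\end{pmatrix}
\]
of the form \eqref{Atilde}, in which the indices $j$ with $\beta_j=\mu$ are
consecutive. A vector of $\ker(\wt A-\mu I)$ is determined by its coordinate
at the last of these indices. So $\wt A$ is a single Jordan cell on its root
space $\cR$ at $\mu$, and the invariant subspaces of $\wt A|\cR$ are totally
ordered. One of them is the root space $\cR_-$ of $\wh B_-$ at $\mu$.

Assume \eqref{visible}, and put $w=P_\mu(\wt A)u$. By the claim, the first
block component of $w$ is nonzero, so $w\notin\cR_-$. The cyclic subspace of
$w$ therefore contains $\cR_-$ strictly. Hence its invariant hyperplane
$\{g(\wt A)w:\ g(\mu)=0\}$ contains $\cR_-$. By the claim for $\wh B_-^*$, the
vector $v$ is not orthogonal to $\cR_-$. The assertion follows.
\end{proof}

\section{SCHR\"ODINGER OPERATORS IN A BOX}

\begin{definition}
An operator $A=S+iF$ is \emph{admissible} if $S$ and $F$ are self-adjoint,
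$\inf\sigma(S)>1$, $S^{-1}$ is a Hilbert--Schmidt operator and $\|F\|<\eps$.
\end{definition}

For such an operator, $\sigma(A)$ is a discrete subset of $\Pi$ and
$\|A^{-1}\|\le1$. We have $A^{-1}=(I+K)S^{-1}$, with $K$ compact and $I+K$
invertible. By Keldysh's theorem \cite[Ch.~V, \S8]{GK}, the root vectors of
$A$ are complete, and so are those of $A^*$.

We will often use the continuity of the Riesz--Dunford calculus of $A^{-1}$,
in the following form.

\medskip\noindent
(C) \emph{Let $A$, $A_k$ be admissible, let $J_k$ be isometries, and suppose
that $\|A_k^{-1}-J_kA^{-1}J_k^*\|\to0$. Then every neighbourhood of
$\sigma(A)\cup\{\infty\}$ contains $\sigma(A_k)$ for large $k$. If $f$ is
holomorphic in such a neighbourhood and $f(\infty)=0$, then
$\|f(A_k)-J_kf(A)J_k^*\|\to0$.}
\medskip

Let $\Om\subset\BR^3$ be an open rectangular box. Let $p>0$, a real vector
field $\ba$ and a complex function $V$ be smooth on $\overline\Om$. Consider
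the form
\begin{equation}\label{form}
\int_\Om\big(|\nabla u-i\ba u|^2+V|u|^2\big)\,p\,dx,\qquad u\in H^1(\Om),
\end{equation}
in $L^2(\Om,p\,dx)$. We always transfer it to $L^2(\Om)$ by the unitary map
$u\mapsto\sqrt p\,u$. The operator so obtained acts on $C_0^\infty(\Om)$ as
$(-i\nabla-\ba)^2+Q+iW$, where
\begin{equation}\label{QW}
Q=\Re V+\frac{\Delta\sqrt p}{\sqrt p},\qquad W=\Im V .
\end{equation}

\begin{definition}
This operator is a \emph{box operator} if it is admissible and every face of
$\Om$ has an interior point near which $p=1$, $\ba=0$ and $V=2$.
\end{definition}

Let $\Gamma$ be a face of $\Om$. A \emph{double} of $\Om$ across $\Gamma$ is a
box $\Om'$ that consists of $\Om$, a slab erected on $\Gamma$, and the mirror
image of $\Om$ in the middle plane of the slab. Writing $X=L^2(\Om)$ and using
the reflection, we have $L^2(\Om')=X\oplus L^2(\mathrm{slab})\oplus X$.

The next statement contains all that we need to know about differential
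operators. It is proved in Section 6.

\begin{proposition}\label{real}
Let $A$ be a box operator on $X=L^2(\Om)$, let $\Gamma$ be a face of $\Om$,
and let $r,\delta>0$. There exist an admissible operator $B$ on a space
$X'=X\oplus\BC^{m+1}$ and a unit vector $d\in\BC^{m+1}$ with the following
properties.

{\rm(i)} $\|B^{-1}-A^{-1}\oplus0\|<\delta$.

{\rm(ii)} The pairs $(B,d)$ and $(B^*,d)$ are observable in $D_r$.

{\rm(iii)} Let $\wt A=(B\oplus0\oplus B)+M$ be any admissible operator on
$\wt X=X'\oplus\BC^\nu\oplus X'$, where $M$ acts in
$\BC d\oplus\BC^\nu\oplus\BC d$ and vanishes on its orthogonal complement.
Then there are box operators $A_k$ on doubles $\Om_k$ of $\Om$ across
$\Gamma$, and isometries $J_k:\wt X\to L^2(\Om_k)$ equal to the identity on
both copies of $X$, such that
\[
\|A_k^{-1}-J_k\wt A^{-1}J_k^*\|\to0 .
\]
The coefficients of $A_k$ and $A$ coincide at the points of $\Om$ whose
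distance from $\Gamma$ exceeds $1$.
\end{proposition}

\section{THE INDUCTIVE STEP}

By a \emph{polynomial in $1/z$} we mean one without constant term.

\begin{definition}
Let $A$ be an admissible operator on $X$, and let $Y$ be a bounded operator on
$X$.

(1) A connected open set $U$ is an \emph{envelope} of $A$ if
$\sigma(A)\subset U\subset\Pi$ and $\Pi\setminus U$ is bounded.

(2) $Y$ is \emph{attained} by $A$ if $\|f(A)-Y\|<\frac14$ for some $f$ that is
holomorphic near $\sigma(A)\cup\{\infty\}$, vanishes near $\infty$ and
satisfies $|f|<\frac14$ on $\sigma(A)$.

(3) A pair $(q,Y)$ is \emph{adapted} to $(A,U)$ if $q$ is a polynomial in
$1/z$, $|q|<\frac14$ on $U$ and $\|q(A)-Y\|<\frac14$.
\end{definition}

An attained operator can have a large norm, since nothing is required of the
derivatives of $f$. The following consequence of Mergelyan's theorem is proved
in Section 6.

\begin{lemma}\label{merg}
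Let $U$ be an envelope of an admissible operator $B$. Let $r>2+\eps$ be such
that $\Pi\setminus U\subset D_{r-1}$, $\sigma(B)\cap\partial D_r=\emptyset$
and $\Lambda=\sigma(B)\cap D_r\ne\emptyset$. Let $f_1,\dots,f_l$ be
holomorphic near $\Lambda$, with $|f_j|<\frac14$ on $\Lambda$, and put $f_j=0$
near $\{|z|\ge r\}$.

For every $\delta>0$ there exist an envelope $U'\subset U$ of $B$, a
nonconstant path $\gamma\subset U'\cap D_r$ containing $\Lambda$, and
polynomials $q_j$ in $1/z$ such that $|q_j|<\frac14$ on $U'$ and
\[
\|q_j(B)-f_j(B)\|<\delta,\qquad \|q_j(B)P^r(B)-f_j(B)\|<\delta .
\]
\end{lemma}

For a double $\Om'$ of $\Om$, define isometries $\iota_\pm:X\to L^2(\Om')$ by
\[
\iota_\pm x=(x,0,\pm x)/\sqrt2 .
\]
Their ranges are orthogonal, and the extension by zero from $\Om$ to $\Om'$
equals $(\iota_++\iota_-)/\sqrt2$. For operators $Y_\pm$ on $X$ we put
\[
[Y_+,Y_-]=\iota_+Y_+\iota_+^*+\iota_-Y_-\iota_-^* .
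\]
In particular, $[Y,Y]=Y\oplus0\oplus Y$.

\begin{proposition}\label{step}
Let $A$ be a box operator on $X=L^2(\Om)$ with an envelope $U$. Let $\Gamma$
be a face of $\Om$, and let $E\ne0$ be an orthogonal projection of finite rank
on $X$. Let $\cY$ be a finite set of operators attained by $A$, and $\cQ$ a
finite set of pairs adapted to $(A,U)$.

Then there exist a box operator $A'$ on a double $\Om'$ of $\Om$ across
$\Gamma$, an envelope $U'$ of $A'$, and a finite set $\cZ$ of operators
attained by $A'$, such that the following hold.

{\rm(a)} If $(q,Y)\in\cQ$, then $(q,[Y,Y])$ is adapted to $(A',U')$.

{\rm(b)} If $Y_+,Y_-\in\cY$, then $[Y_+,Y_-]$ is attained by $A'$, and there
is $q$ such that $(q,[Y_+,Y_-])$ is adapted to $(A',U')$.

{\rm(c)} If $u,v\in L^2(\Om')$ satisfy
\[
\|u\|,\|v\|\le2,\qquad \|E\iota_+^*u\|\ge\tfrac14,\qquad
\|E\iota_-^*v\|\ge\tfrac14,
\]
then $\Re\langle Zu,v\rangle>1$ for some $Z\in\cZ$.

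{\rm(d)} The coefficients of $A'$ and $A$ coincide at the points of $\Om$
whose distance from $\Gamma$ exceeds $1$.
\end{proposition}

\begin{proof}
Bounded operators on $X$ will be extended by zero to larger spaces without
change of notation.

\smallskip
\emph{Step 1. Choice of $r$.} For each $Y\in\cY$ fix a function $f_Y$ showing
that $Y$ is attained. Choose $r>2+\eps$ with
$\sigma(A)\cap\partial D_r=\emptyset$, so large that
$\Pi\setminus U\subset D_{r-1}$ and all $f_Y$ vanish for $|z|>r-1$. Write
$E=\sum_j\langle\cdot,e_j\rangle e_j$ and approximate the vectors $e_j$ by
linear combinations of root vectors of $A^*$ and of $A$. We see that, if $r$
is large enough, there are bounded operators $C_\pm$ with
\[
\|E-C_+P^r(A)\|<\tfrac1{16},\qquad \|E-C_-P^r(A)^*\|<\tfrac1{16}.
\]

\smallskip
\emph{Step 2. Splitting of the spectrum.} Take $B$ and $d$ from Proposition
\ref{real}, and put
\[
B_\pm=B\pm\tau\langle\cdot,d\rangle d,\qquad \tau>0 .
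\]
Fix $\delta$ and $\tau$ so small that $B_\pm$ are admissible, their spectra
lie in $U\setminus\partial D_r$, and
\begin{gather}
\|E-C_+P^r(B_+)\|<\tfrac1{16},\qquad \|E-C_-P^r(B_-)^*\|<\tfrac1{16},
\label{EC}\\
\|q(B_\pm)-Y\|<\tfrac14\quad\text{for }(q,Y)\in\cQ,\label{oldq}\\
\|f_Y(B_\pm)-Y\|<\tfrac14\ \text{ and }\ |f_Y|<\tfrac14\text{ on }
\sigma(B_\pm)\quad\text{for }Y\in\cY.\label{oldf}
\end{gather}
This is possible by (C).

An eigenvector of $B_\pm$ orthogonal to $d$ is an eigenvector of $B$, and the
same is true for the adjoints. Hence $(B_\pm,d)$ and $(B_\pm^*,d)$ are
observable in $D_r$. If $B_+u=\la u$ and $B_-^*v=\bar\la v$, then
$2\tau\langle u,d\rangle\langle d,v\rangle=0$. Consequently, $B_+$ and $B_-$
have no common eigenvalue in $D_r$.

For $Y_+,Y_-\in\cY$ we can therefore consider the function equal to $f_{Y_+}$
near $\sigma(B_+)$ and to $f_{Y_-}$ near $\sigma(B_-)$. Apply Lemma \ref{merg}
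to $\wh B=B_+\oplus B_-$ and to all these functions. By \eqref{oldf}, we
obtain $U'\subset U$, a path $\gamma$ and, for each pair $(Y_+,Y_-)$, a
polynomial $q$ in $1/z$ such that $|q|<\frac14$ on $U'$ and
\begin{equation}\label{newq}
\|q(\wh B)-Y_+\oplus Y_-\|<\tfrac14,\qquad
\|q(\wh B)P^r(\wh B)-Y_+\oplus Y_-\|<\tfrac14 .
\end{equation}

\smallskip
\emph{Step 3. The chain.} Apply Proposition \ref{chain} to $B_\pm$, $d_\pm=d$
and $\gamma$, with $\eta=(32\max\|C_\pm\|)^{-1}$ and a small $\rho$. We get an
operator $\wt A$ with $\|\wt A-T\|\le\rho$, where $T=B_+\oplus N\oplus B_-$
and $N$ is a diagonal matrix with entries on $\gamma$.

The size of $N$ depends on $\rho$. However, since $N$ is normal, the resolvent
of $T$ is bounded independently of $N$ on every compact set disjoint from
$\sigma(\wh B)\cup\gamma$. This applies to $\{0\}$, to $\partial D_r$ and to
the closure of $\Pi\setminus U'$. Also, $\gamma$ is a compact subset of $\Pi$.
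It follows that for small $\rho$ the operator $\wt A$ is admissible and
$\sigma(\wt A)\subset U'\setminus\partial D_r$. Moreover, as $\rho\to0$,
\[
\|P^r(\wt A)-P^r(T)\|\to0,\qquad \|q(\wt A)-q(T)\|\to0
\]
for each of the polynomials in \eqref{oldq} and \eqref{newq}. For these
polynomials, $\|q(N)\|\le\max_\gamma|q|<\frac14$. Thus we can fix $\rho$ so
that
\begin{equation}\label{tildeq}
\begin{gathered}
\|q(\wt A)-Y\oplus0\oplus Y\|<\tfrac14\quad\text{for }(q,Y)\in\cQ,\\
\|q(\wt A)-Y_+\oplus0\oplus Y_-\|<\tfrac14,\qquad
\|q(\wt A)P^r(\wt A)-Y_+\oplus0\oplus Y_-\|<\tfrac14,
\end{gathered}
\end{equation}
where the second line refers to the polynomials in \eqref{newq}. The last
inequality shows that $Y_+\oplus0\oplus Y_-$ is attained by $\wt A$.

Consider the set of pairs $(u,v)$ with $\|u\|,\|v\|\le2$, $\|Eu_+\|\ge\frac14$
and $\|Ev_-\|\ge\frac14$. It is weakly compact, because $E$ has finite rank.
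By \eqref{EC}, such a pair satisfies $\|C_+P^r(B_+)u_+\|\ge\frac18$ and
$\|C_-P^r(B_-)^*v_-\|\ge\frac18$, which implies \eqref{visible}. So there is
an operator $\wt Z=g(\wt A)P_\mu(\wt A)$ with $g(\mu)=0$ such that, after
multiplying $g$ by a constant,
\[
\Re\langle\wt Zu,v\rangle>1 .
\]
Since $\wt Z$ has finite rank, this inequality defines a weakly open subset of
our set of pairs. Hence finitely many operators $\wt Z$ serve all pairs. Each
of them is attained by $\wt A$, by means of a function that vanishes on
$\sigma(\wt A)$.

\smallskip
\emph{Step 4. Return to a box operator.} Introduce in
$X'\oplus\BC^\nu\oplus X'$ new orthogonal coordinates $(u_1,k,u_2)$ by
$u_\pm=(u_1\pm u_2)/\sqrt2$. This does not change $B\oplus0\oplus B$, so
$\wt A$ has the form required in Proposition \ref{real}(iii). For the
isometries $J_k$ given there,
\[
J_k(Y_+\oplus0\oplus Y_-)J_k^*=[Y_+,Y_-],
\]
and the $X$ component of $(J_k^*u)_\pm$ is $\iota_\pm^*u$. Take $A'=A_k$ with
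large $k$, and let $\cZ$ consist of the operators $J_k\wt ZJ_k^*$. Then (c)
and (d) hold. By (C) and \eqref{tildeq}, $U'$ is an envelope of $A'$, the
elements of $\cZ$ are attained by $A'$, and (a), (b) hold as well.
\end{proof}

\section{PROOF OF THEOREM \ref{main}}

\subsection{The operator}
Let $\Om_1=(-1,1)^3$, and let $A_1=-\Delta+2$ with the Neumann condition. Put
$U_1=\Pi$, $\cY_1=\{0\}$, $\cQ_1=\emptyset$. We apply Proposition \ref{step}
repeatedly, using the six directions of faces in cyclic order. The boxes
$\Om_n$ exhaust $\BR^3$. We regard $X_n=L^2(\Om_n)$ as subspaces of
$L^2(\BR^3)$, and denote by $\chi_n$ the orthogonal projection onto $X_n$. Fix
a dense sequence in $L^2(\BR^3)$ whose first term does not vanish on $\Om_1$.
At the $n$th step we let $E=E_n$ be the projection onto the span of the images
under $\chi_n$ of its first $n$ terms. Then $E_n\to I$ strongly.

The $n$th step gives $A_{n+1}$, $U_{n+1}$ and $\cZ_{n+1}$. We put
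\[
\cY_{n+1}=\cZ_{n+1}\cup\{[Y_+,Y_-]:\ Y_\pm\in\cY_n\},
\]
and let $\cQ_{n+1}$ consist of the pairs provided by (a) and (b). Note that
$0\in\cY_n$ for all $n$.

By (d), on every compact set the coefficients of $A_n$ do not depend on $n$
when $n$ is large. Thus \eqref{QW} defines smooth $\ba$, $Q$, $W$ on $\BR^3$,
with $|W|\le\eps$. The expression $L=(-i\nabla-\ba)^2+Q$ satisfies $L\ge I$ on
$C_0^\infty$. Suppose that $x\in L^2$ is orthogonal to $LC_0^\infty$. Then $x$
is smooth and $Lx=0$, so for real $\phi\in C_0^\infty$,
\[
\|\phi x\|^2\le\langle L(\phi x),\phi x\rangle=\|\,|\nabla\phi|\,x\|^2 .
\]
Letting $\phi\to1$ with $\sup|\nabla\phi|\to0$, we get $x=0$. This proves (1)
and (2).

Since $C_0^\infty$ is a core for $A=A_0+iW$, the set $AC_0^\infty$ is dense.
For $x\in C_0^\infty$ and large $n$ we have $A_n^{-1}\chi_nAx=x$. As
$\|A_n^{-1}\|\le1$, it follows that $A_n^{-1}\chi_n\to A^{-1}$ strongly. Hence
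\begin{equation}\label{strong}
q(A_n)\chi_n\to q(A)\quad\text{strongly}
\end{equation}
for every polynomial $q$ in $1/z$.

\subsection{Absence of invariant subspaces}
Let $x,y\in L^2(\BR^3)$ be unit vectors. It suffices to find a polynomial $q$
in $1/z$ with $\langle q(A)x,y\rangle\ne0$. We use the averaging argument of
\cite{Cl}, \cite{Bad}.

Fix $n$ such that $\|x-E_nx\|\le\frac18$ and $\|y-E_ny\|\le\frac18$. Put
$C=\max\{\|Z\|:Z\in\cZ_{n+1}\}$. Choose $m\ge1$ such that, for $N=n+1+m$,
\begin{equation}\label{tail}
C\,\|x-\chi_Nx\|\,\|y-\chi_Ny\|<\tfrac14 .
\end{equation}
For $s\in\{+,-\}^m$, let $\iota_s:X_{n+1}\to X_N$ be the product of the
corresponding isometries $\iota_\pm$ of the last $m$ steps. Their ranges are
mutually orthogonal, and the inclusion of $X_{n+1}$ in $X_N$ is
$2^{-m/2}\sum_s\iota_s$. Put
\[
x_s=2^{m/2}\iota_s^*\chi_Nx,\qquad y_s=2^{m/2}\iota_s^*\chi_Ny .
\]
Since $E_nx\in X_{n+1}$, we have $x_s-E_nx=2^{m/2}\iota_s^*\chi_N(x-E_nx)$, so
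that
\[
2^{-m}\sum_s\|x_s-E_nx\|^2\le\tfrac1{64}.
\]
Hence $\|x_s-E_nx\|>\frac14$ for at most a quarter of all $s$, and the same
holds for $y$. Call $s$ \emph{good} if $\|x_s-E_nx\|\le\frac14$ and
$\|y_s-E_ny\|\le\frac14$. At least half of all $s$ are good. For a good $s$,
we have $\|x_s\|,\|y_s\|\le2$ and, with $\iota_\pm:X_n\to X_{n+1}$,
\[
\|E_n\iota_+^*x_s\|\ge\frac{\|E_nx\|}{\sqrt2}-\frac14
\ge\frac7{8\sqrt2}-\frac14>\frac14 .
\]
Likewise $\|E_n\iota_-^*y_s\|>\frac14$. By (c), there is $Z_s\in\cZ_{n+1}$
with $\Re\langle Z_sx_s,y_s\rangle>1$. Put $Z_s=0$ for the remaining $s$, and
$Y=\sum_s\iota_sZ_s\iota_s^*$. Then $\|Y\|\le C$ and
\begin{equation}\label{half}
\Re\langle Y\chi_Nx,\chi_Ny\rangle
=2^{-m}\sum_s\Re\langle Z_sx_s,y_s\rangle\ge\tfrac12 .
\end{equation}

The operator $Y$ has the form $[Y_+,Y_-]$ with $Y_\pm\in\cY_{N-1}$. So there
is $q$ with $(q,Y)\in\cQ_N$. By (a), the same $q$ satisfies
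$\|q(A_j)-Y^{(j)}\|<\frac14$ for all $j\ge N$, where $Y^{(N)}=Y$ and
$Y^{(j+1)}=Y^{(j)}\oplus0\oplus Y^{(j)}$. The space $X_N$ reduces $Y^{(j)}$,
the restriction to it is $Y$, and $\|Y^{(j)}\|\le C$. Therefore
\eqref{strong}, \eqref{tail} and \eqref{half} give
\[
\Re\langle q(A)x,y\rangle\ge\tfrac12-\tfrac14
-C\,\|x-\chi_Nx\|\,\|y-\chi_Ny\|>0 .
\]
The theorem is proved. \qed

\begin{remarks}
(1) The function $W$ is small but does not decay at infinity, because each
step reproduces all that has been built before. The theorem therefore does not
settle the classical question whether an operator with \emph{compact}
imaginary part on a complex Hilbert space must have a nontrivial invariant
subspace; see \cite{LS}.

(2) The magnetic field is used only to realize the matrix $M$ in Proposition
\ref{real}, which is not symmetric. We do not know whether one can take
$\ba=0$. We obtain no bounds for $Q$ and $\ba$, and we do not know whether
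they can be chosen bounded.
\end{remarks}

\section{PROOFS OF AUXILIARY STATEMENTS}

\begin{proof}[Proof of Lemma \ref{merg}]
The set $U\cap D_r$ is connected, because $U$ is connected and contains the
connected set $\Pi\cap\{r-1<|z|<r\}$. Surround the points of $\Lambda$ by
disjoint closed discs in $U\cap D_r$, near which all $f_j$ are holomorphic and
$|f_j|<\frac14$. Starting from one disc, attach the others one at a time by
simple polygonal arcs in $U\cap D_r$. Each arc should meet the discs and the
previous arcs only at its ends. Let $K_0$ be the resulting tree of discs and
arcs. Join $K_0$ to $\partial D_r$ by one more such arc in $U$, and let $K$ be
the union of $K_0$, this arc and $\{|z|\ge r\}\cup\{\infty\}$.

The image of $K$ under $1/z$ is a compact set with connected complement.
Extend $f_j$ continuously along the arcs, keeping $|f_j|<\frac14$. By
Mergelyan's theorem, $f_j$ is a uniform limit on $K$ of polynomials in $1/z$.
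The constant terms can be dropped, since $f_j(\infty)=0$. The interior of $K$
contains $\sigma(B)\cup\{\infty\}$. So sufficiently close approximants $q_j$
satisfy both operator inequalities, as well as $|q_j|<\frac14$ on $K$. Let
$U'$ be the component of $\{z\in U:\max_j|q_j(z)|<\frac14\}$ that contains the
connected set $K\cap\Pi$, and take $\gamma$ in $K_0$.
\end{proof}

It remains to prove Proposition \ref{real}. We will use a standard variant of
the Mosco convergence of forms \cite{Mos}.

\begin{lemma}\label{mosco}
Let $S+iF$ be an admissible operator on $X$, and let $\fs$ be the form of $S$.
Let $S_k$ be self-adjoint operators on spaces $X_k$, with forms $\fs_k$ having
a common lower bound, and let $J_k:X\to X_k$ be isometries. Assume the
following.

{\rm($\alpha$)} If $\fs_k[u_k]+\|u_k\|^2$ is bounded along a subsequence, then
along a further subsequence $\|u_k-J_ku\|\to0$ for some $u$ with
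$\fs[u]\le\liminf\fs_k[u_k]$.

{\rm($\beta$)} For each $u$ in a core of $\fs$ there are $u_k$ with
$\|u_k-J_ku\|\to0$ and $\fs_k[u_k]\to\fs[u]$.

Let $F_k$ be uniformly bounded self-adjoint operators with $J_k^*F_kJ_k\to F$
weakly. Then $\liminf\inf\sigma(S_k)\ge\inf\sigma(S)$ and
\[
\|(S_k+iF_k)^{-1}-J_k(S+iF)^{-1}J_k^*\|\to0 .
\]
\end{lemma}

\begin{proof}
The first assertion follows from ($\alpha$). Let $f_k\in X_k$ be unit vectors.
Passing to a subsequence, assume that $J_k^*f_k\to f$ weakly. The vector
$u_k=S_k^{-1}f_k$ minimizes $\fs_k[u]-2\Re\langle f_k,u\rangle$. By ($\alpha$)
and ($\beta$), along a further subsequence $\|u_k-J_ku\|\to0$, where $u$
minimizes $\fs[u]-2\Re\langle f,u\rangle$. Thus
$u=S^{-1}f=\lim S^{-1}J_k^*f_k$. This proves that
$\|S_k^{-1}-J_kS^{-1}J_k^*\|\to0$.

Put $R=(S+iF)^{-1}$ and $R_k=(S_k+iF_k)^{-1}$. Since $S^{-1}$ and $R$ are
compact,
\[
(I+iS_k^{-1}F_k)J_kRJ_k^*=J_k(R+iS^{-1}FR)J_k^*+o(1)=S_k^{-1}+o(1)
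\]
in norm. It remains to multiply by the uniformly bounded operators
$(I+iS_k^{-1}F_k)^{-1}=I-iR_kF_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Let $\Gamma_0$ be an open disc in $\Gamma$ near which $p=1$, $\ba=0$, $V=2$.

\smallskip
\emph{Step 1. Adding a port.} Take $o\in\Gamma_0$ and write $t=|x-o|$. Choose
a small half-ball in $\Om$ centered at $o$, of radius less than $1$, in which
the coefficients are constant. Let $w\ge1$ be a smooth function of $t>0$ such
that $w=1/t$ near $o$ and $w=1$ outside this half-ball. In \eqref{form},
replace
\[
p\ \text{ by }\ pw^2,\qquad V\ \text{ by }\ V-\Delta w/w .
\]
The new potential is smooth, because $\Delta w=0$ near $o$. As the domain we
take all $u$ with $\int(|u|^2+|\nabla u|^2)w^2\,dx<\infty$.

Let $u^\circ(t)$ be the mean of $u$ over the hemisphere of radius $t$ about
$o$. For small $t_1<t_2$, the Cauchy--Schwarz inequality and the Poincar\'e
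inequality on the hemisphere give
\begin{equation}\label{hardy}
\int_{t_1}^{t_2}\Big|\frac{du^\circ}{dt}\Big|^2dt
+\int_{t_1<t<t_2}\frac{|u-u^\circ|^2}{t^4}\,dx
\le C\int_{t_1<t<t_2}\frac{|\nabla u|^2}{t^2}\,dx .
\end{equation}
Hence the \emph{charge} $c(u)=u^\circ(+0)$ exists and is continuous on the
domain. By \eqref{hardy} and the one-dimensional Hardy inequality,
$|u-c(u)|^2t^{-4}$ is integrable near $o$. Using cut-off functions, we see
that the smooth functions that are constant near $o$ form a core. Those
vanishing near $o$ are dense in $\ker c$.

Add to the form the term $\beta|c(u)|^2$ with $\beta>0$. By means of the map
$u\mapsto(\sqrt p\,wu,\,c(u))$, regard it as a closed densely defined form
$\fb'$ in $X\oplus\BC$. Let $A'$ be the corresponding operator. For $u$
vanishing near $o$,
\[
\int|\nabla(wu)|^2dx=\int\big(|\nabla u|^2-|u|^2\Delta w/w\big)w^2\,dx .
\]
Functions vanishing near a point are dense in $H^1(\Om)$. Therefore the
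restriction of $\fb'$ to $\ker c$ is the form of $A$. So the form domain has
been enlarged by one dimension, and by the min-max principle the real part of
$A'$ has a Hilbert--Schmidt resolvent. The imaginary part of $A'$ is
$\Im V\oplus0$. Lemma \ref{mosco} applies as $\beta\to\infty$. It shows that
$A'$ is admissible for large $\beta$, and that $(A')^{-1}\to A^{-1}\oplus0$ in
norm. We say that $A'$ is obtained by \emph{adding a port} at $o$.

Suppose that $A\phi=\la\phi$. Near $o$, the function $\phi$ solves
$-\Delta\phi=(\la-2)\phi$ with the Neumann condition, so it is real analytic
up to $\Gamma_0$. For every $h$ in the domain of $\fb'$,
\begin{equation}\label{green}
\fb'(\phi,h)-\la\langle\phi,h\rangle=-2\pi\,\phi(o)\,\overline{c(h)} .
\end{equation}
Indeed, both sides vanish if $c(h)=0$. It remains to take the element $h$ that
corresponds to a cut-off function equal to $1$ near $o$. Integration by parts
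outside the half-ball of radius $t$ leaves only the boundary term
$-\int t^{-2}\partial_t(t\phi)\,dS$ over the hemisphere, and this tends to
$-2\pi\phi(o)$. The same identity holds for the adjoint forms.

\smallskip
\emph{Step 2. Observability.} An eigenfunction of $A$ or $A^*$ cannot vanish
on an open part of $\Gamma_0$. Otherwise it has zero Cauchy data there and
vanishes in an open subset of $\Om$. It satisfies locally an inequality
$|\Delta\phi|\le C(|\phi|+|\nabla\phi|)$, so it would vanish identically by
the unique continuation theorem \cite{Ar}. We can therefore choose $o$ so
that, for each $\la\in\sigma(A)\cap D_r$, both $\ker(A-\la I)$ and
$\ker(A^*-\bar\la I)$ contain a function not vanishing at $o$.

Let $\la\in D_r$. By \eqref{green}, the vectors of $\ker(A'-\la I)$ with zero
charge are exactly the functions in $\ker(A-\la I)$ that vanish at $o$. If
$\la\in\sigma(A)$, the adjoint version of \eqref{green} shows that every
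vector of $\ker(A'-\la I)$ has zero charge. Thus
\[
\dim\ker(A'-\la I)\le\max\{1,\ \dim\ker(A-\la I)-1\}.
\]
Moreover, if $\dim\ker(A-\la I)\le1$, then $A'$ has no eigenvector for $\la$
with zero charge. The same statements hold for the adjoints.

All this can be repeated with $A'$ in place of $A$, using a new point of
$\Gamma_0$ and a half-ball disjoint from the previous one. Note that the
charges of an eigenvector are determined by its component in $X$. After
finitely many repetitions we get an admissible operator $B_0$ on
$X\oplus\BC^m$, with ports $o_1,\dots,o_m$ and charges $c_1,\dots,c_m$, such
that $c_m\ne0$ on all eigenvectors of $B_0$ and $B_0^*$ with eigenvalues in
$D_r$.

Add one more coordinate $\xi$, with basis vector $d$, and add
$2\Re(c_m\bar\xi)+\beta|\xi|^2$ to the form. Let $B$ be the resulting
operator. An eigenvector of $B$ with $\xi=0$ has $c_m=0$ and is an eigenvector
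of $B_0$; the same holds for $B^*$. This gives (ii). If the successive
constants $\beta$ are large enough, then by Lemma \ref{mosco} the operator $B$
is admissible and satisfies (i).

\smallskip
\emph{Step 3. The structure in the slab.} From now on, $w$ denotes the product
of the weights of all ports, and $V$ the modified potential. Let $\wt A$ be as
in (iii). In $\BC d\oplus\BC^\nu\oplus\BC d$ choose an orthonormal basis of
eigenvectors of $\Im M$. Let $(z_j)$ be the list consisting of the coordinates
in this basis and the $2m$ charges. The form of $\wt A$ is the sum of the two
integrals \eqref{form}, with weight $pw^2$, and of a finite form with diagonal
imaginary part. The latter can be written as
\begin{equation}\label{graph}
\sum_{j<k}b_{jk}\,|z_k-e^{i\theta_{jk}}z_j|^2+\sum_jv_j|z_j|^2,
\end{equation}
with $b_{jk}\ge0$, $\theta_{jk}\in\BR$ and $|\Im v_j|<\eps$. The charges at
$o_1,\dots,o_{m-1}$ do not enter the first sum.

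For each port we fix a configuration in the reference slab
$\BR^2\times[0,1]$. It contains two disjoint closed polyhedra $K_j$, called
\emph{nodes}, one for each of the two charges at this port. The first node
contains the unit disc of the lower plane and does not meet the upper plane.
The second one is placed in the opposite way. For the port $o_m$ we add,
inside the open slab, a node for each of the remaining coordinates $z_j$. If
$b_{jk}>0$, we also add a cube $L_{jk}$ of side $h$, called a \emph{link},
with two opposite faces lying on $K_j$ and $K_k$. All nodes are closures of
connected Lipschitz domains, and nodes and links have no other contacts. Such
a configuration exists because every finite graph embeds in $\BR^3$.

Let $\Om_\ell$ be the double of $\Om$ with a slab of thickness $\ell$. Shrink
each configuration by the factor $\ell$ and place it in the slab above its
port. On $\Om$ and on its mirror image we use the weight
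$p\min(w,1/\ell)^2$ and the coefficients $\ba$, $V$. In the slab we use the
following coefficients:
\[
\begin{array}{l|ccc}
&\text{weight}&\ba&V\\ \hline
\text{node }K_j&(\ell^3|K_j|)^{-1}&0&v_j\\
\text{link }L_{jk}&b_{jk}/(h\ell)&\theta_{jk}\mathbf e_{jk}/(h\ell)&0\\
\text{the rest}&\ell^2&0&0
\end{array}
\]
Here $|K_j|$ is the volume before shrinking, and $\mathbf e_{jk}$ is the unit
vector along the link, directed from $K_j$ to $K_k$. Denote the resulting
weight by $p_\ell$, and the operator defined by \eqref{form} by $A_\ell$. Let
$J_\ell$ be the identity on both copies of $X$, and let it send the basis
vector of the coordinate $z_j$ to the normalized indicator of the $j$th node.
It is an isometry, and $J_\ell^*(\Im A_\ell)J_\ell=\Im\wt A$. We check the
hypotheses of Lemma \ref{mosco} as $\ell\to0$. The potentials are uniformly
bounded, so only the kinetic energies and the norms need attention.

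\smallskip
\emph{Step 4. Condition $(\beta)$.} Take an element of the form domain of
$\wt A$ whose two functions are smooth and constant near the ports. Extend
these functions to the slab as follows. On the $j$th node put $u_\ell=z_j$. On
a link, with axial parameter $s\in[0,1]$, put
\[
u_\ell=e^{i\theta_{jk}s}\big((1-s)z_j+se^{-i\theta_{jk}}z_k\big).
\]
These data are bounded and have Lipschitz constant $O(1/\ell)$. Extend them to
the rest of the slab with bounds of the same order. The links contribute
exactly the first sum in \eqref{graph} to the energy, and the nodes contribute
the second. The rest of the slab contributes
$O(\ell^2\cdot\ell^{-2}\cdot\ell)$. The weighted measures of the links, of
the rest of the slab and of the half-balls $t<\ell$ tend to zero. This proves
($\beta$).

\smallskip
\emph{Step 5. Condition $(\alpha)$.} Let $u_\ell\in H^1(\Om_\ell)$ have
bounded weighted norms and energies. Passing to a subsequence, we may assume
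that on each copy of $\Om$ they converge to a function $u$, weakly in $H^1$
and strongly in $L^2$. By lower semicontinuity away from the ports, the energy
of $u$ with the weight $pw^2$ does not exceed the lower limit of the energies
of $u_\ell$ on this copy.

Consider one port. By \eqref{hardy}, the means $u_\ell^\circ$ are uniformly
H\"older continuous for $t\ge\ell$. Hence $u^\circ_\ell(\ell)\to c(u)$. The
same inequality gives
\[
\int_{\ell<t<\delta}|u_\ell|^2t^{-2}\,dx\le C\delta
\]
for small $\delta$. Let $\wt u_\ell(y)=u_\ell(o+\ell y)$. The weight equals
$\ell^{-2}$ for $t<\ell$, so the Dirichlet integral of $\wt u_\ell$ over the
unit half-ball is $O(\ell)$. Thus $\wt u_\ell\to c(u)$ in $H^1$ of this
half-ball. In particular, the region $t<\ell$ contributes $O(\ell)$ to the
squared norm. It follows that $\sqrt{p_\ell}\,u_\ell\to\sqrt p\,wu$ in
$L^2(\Om)$.

On a node $K_j$, the functions $\wt u_\ell$ are bounded in $L^2$, and their
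Dirichlet integrals are $O(\ell^2)$. So we may assume that they converge in
$H^1(K_j)$ to a constant $z_j$. If the node corresponds to a charge,
comparison of the traces on the unit disc shows that $z_j=c(u)$.

On a link, apply the Cauchy--Schwarz inequality to
$e^{-i\theta_{jk}s}\wt u_\ell$ along the segments parallel to the axis. The
energy of the link is at least $b_{jk}$ times the mean value, over a
cross-section, of
\[
\big|\wt u_\ell|_{s=1}-e^{i\theta_{jk}}\wt u_\ell|_{s=0}\big|^2 .
\]
By the convergence of traces, the lower limit of this energy is at least
$b_{jk}|z_k-e^{i\theta_{jk}}z_j|^2$. Integration along the same segments shows
that $\wt u_\ell$ is bounded in $L^2(L_{jk})$. So the link contributes
$O(\ell^2)$ to the squared norm.

Finally, $p_\ell\ge\ell^2$ in the whole slab for small $\ell$, and
$|\nabla|u_\ell||\le|\nabla u_\ell-i\ba u_\ell|$. Integrating across the slab,
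we get
\[
\ell^2\int_{\rm slab}|u_\ell|^2dx
\le2\ell^3\int_\Gamma|u_\ell|^2dS
+2\ell^4\int_{\rm slab}\big|\nabla|u_\ell|\big|^2dx=O(\ell^2).
\]
So the rest of the slab is negligible too, and ($\alpha$) is proved.

\smallskip
\emph{Step 6. Smoothing.} By Lemma \ref{mosco}, $A_\ell$ is admissible for
small $\ell$, and $\|A_\ell^{-1}-J_\ell\wt A^{-1}J_\ell^*\|\to0$. For a fixed
$\ell$, the coefficients of $A_\ell$ are bounded and $p_\ell$ is bounded away
from zero. They are smooth outside the closed slab and the half-balls
$t\le\ell$. Mollify them in a thin neighbourhood of this set. We get smooth
coefficients that obey the same bounds and converge almost everywhere.

Lemma \ref{mosco} applies once more, with identity maps as the isometries.
Condition ($\alpha$) follows from Rellich's theorem and weak lower
semicontinuity, and ($\beta$) from dominated convergence. So $A_\ell^{-1}$ is
a norm limit of inverses of admissible operators with smooth coefficients.

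The coefficients have not been changed near the distinguished points of the
five faces of $\Om$ other than $\Gamma$. These points and their mirror images
provide such points on all six faces of $\Om_\ell$. Thus the smoothed
operators are box operators, and (iii) is proved.
\end{proof}

\end{document}
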